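\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,microtype}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}{Conjecture}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\eps}{\varepsilon}

\title[Accessibility in dimension three]{Accessibility of partially hyperbolic diffeomorphisms in dimension three}
\author{Claude}
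\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every $C^1$ partially hyperbolic diffeomorphism of a closed three-manifold with non-virtually-solvable fundamental group is accessible, as predicted by the Hertz--Hertz--Ures Accessibility Conjecture. The new step is to show, with no recurrence assumption, that the invariant branching foliations carry no transverse measure and have no proper minimal set of bubble leaves. A theorem of Fenley and Potrie on transverse foliations then makes a finite lift of an iterate a collapsed Anosov flow, and the accessibility theorem of Feng and Ures applies.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

\subsection{Motivation and historical remarks}

Let $f$ be a partially hyperbolic diffeomorphism of a closed manifold $M$, with invariant splitting
\[
TM=E^s\oplus E^c\oplus E^u.
\]
One calls $f$ \emph{accessible} when every pair of points is connected by a path made of finitely many strong stable and strong unstable arcs. This property goes back to Brin and Pesin~\cite{BP74}, and it is the geometric half of the Pugh--Shub approach to stable ergodicity. For one-dimensional center it is open and dense~\cite{Did03,BHHTU08}.

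In dimension three one can ask for a complete list of exceptions. Hertz, Hertz and Ures~\cite{HHU08} proposed, in the conservative setting, that exceptions occur only on a few torus bundles. The version without an invariant volume is recorded in~\cite[Conjecture 2]{FU26}.

\begin{conjecture}[Hertz--Hertz--Ures]\label{conj}
On a closed connected three-manifold whose fundamental group is not virtually solvable, all $C^1$ partially hyperbolic diffeomorphisms are accessible.
\end{conjecture}

Fenley and Potrie verified this for discretized Anosov flows~\cite{FP22}, and for collapsed Anosov flows without wandering points~\cite{FP24}. Feng and Ures treated maps without periodic points~\cite{FU25} and, most recently, all collapsed Anosov flows~\cite{FU26}. By another theorem of Fenley and Potrie~\cite[Theorem A]{FP25}, every chain-transitive partially hyperbolic diffeomorphism of such a manifold is a collapsed Anosov flow. The conjecture is therefore known for chain-transitive maps, and the remaining problem concerns maps with a proper attractor.

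\subsection{Accessibility and classification without recurrence}

Our main result is Conjecture~\ref{conj}.

\begin{theorem}\label{thm:main}
Let $M$ be a closed connected three-manifold with non-virtually-solvable fundamental group. Every $C^1$ partially hyperbolic diffeomorphism $f:M\to M$ is accessible.
\end{theorem}

This removes the collapsed Anosov hypothesis from~\cite[Theorem 1.1]{FU26}. The hypothesis on $\pi_1(M)$ cannot be dropped, as partially hyperbolic automorphisms of the torus show. We deduce the theorem from the following classification.

\begin{theorem}\label{thm:class}
Let $f$ and $M$ be as in Theorem~\ref{thm:main}. If $E^s$, $E^c$ and $E^u$ have orientations preserved by $Df$, then $f$ is a strong collapsed Anosov flow. In general, this holds for a lift of an iterate of $f$ to a finite cover.
\end{theorem}

A classification without chain transitivity is announced in~\cite{FP25} as forthcoming work of Fenley, Hammerlindl and Potrie. Their stated route is to extend the theorem on transverse foliations in~\cite{FP25} to arbitrary taut foliations. To our knowledge that work has not appeared, and we do not use it. We keep the existing theorem on transverse foliations and use the dynamics to supply what chain transitivity supplied in~\cite{FP25}.

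Together with the solvable case, due to Hammerlindl and Shi~\cite{HS21}, Theorem~\ref{thm:main} gives the list of exceptions on all three-manifolds.

\begin{corollary}\label{cor:all}
Let $f$ be a $C^{1+\alpha}$ partially hyperbolic diffeomorphism of any closed connected three-manifold. If $f$ is not accessible, then either some closed surface is tangent to $E^s\oplus E^u$, or $f$ is Anosov and $E^s\oplus E^u$ is integrable.
\end{corollary}

\subsection{Transverse measures and bubble leaves}

Under the orientation hypothesis, Burago and Ivanov~\cite{BI08} constructed invariant branching foliations tangent to $E^s\oplus E^c$ and $E^c\oplus E^u$. These are approximated by transverse foliations $\cF^{cs}$ and $\cF^{cu}$, whose intersection we denote by $\cG$. A Gromov hyperbolic lifted leaf is a \emph{bubble leaf} if all rays of $\wt\cG$ in it converge to one and the same ideal point~\cite{FP25}.

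In~\cite{FP25}, chain transitivity serves to make both foliations minimal with Gromov hyperbolic leaves. Minimality is false in general, already for time-one maps of nontransitive Anosov flows. The next theorem is our substitute, and its proof occupies most of the paper.

\begin{theorem}\label{thm:fol}
Let $f$ and $M$ be as in Theorem~\ref{thm:main}, with invariant orientations of the three bundles. Let $\cF$ be $\cF^{cs}$ or $\cF^{cu}$.
\begin{enumerate}
\item[(i)] The foliation $\cF$ has no nonzero invariant transverse measure. In particular, its lifted leaves are uniformly Gromov hyperbolic.
\item[(ii)] If $\cF$ has a nonempty closed sublamination consisting of bubble leaves, then $\cF$ is minimal.
\end{enumerate}
\end{theorem}

For chain-transitive maps, Gromov hyperbolicity is due to Fenley and Potrie~\cite{FP22}; see~\cite[Theorem 2.9]{FP25}. On circle bundles over higher-genus surfaces, the obstruction to (i) is a lamination by vertical leaves. It was excluded under additional hypotheses by Hammerlindl, Potrie and Shannon~\cite{HPS18}, and in general by Hammerlindl and Potrie~\cite{HP25}. Our argument uses no Seifert structure.

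The proof of Theorem~\ref{thm:fol} is independent of the preprints~\cite{FP25,FU26}. The passage to Theorems~\ref{thm:class} and~\ref{thm:main} depends on them, through the statements in Section~\ref{sec:quoted}.

\subsection{Idea of the proof}

Both parts of Theorem~\ref{thm:fol} reduce to the study of a proper minimal set of center-stable leaves with cyclic fundamental groups. Such a set has a boundary leaf $S_0$, fixed by a lift $g$ of an iterate of $f$. Let $\gamma$ generate the stabilizer of $S_0$. The gap next to $S_0$ becomes thin at infinity in $S_0/\langle\gamma\rangle$, while $g$ expands its unstable segments. As a result, $g$ and $\gamma$ act cocompactly on the gap with $S_0$ removed.

Suppose that an invariant closed part of the gap traps stable half-leaves. Along such a half-leaf we measure the drift in the direction of $g$. Positive drift would give the half-leaf finite length. Zero drift would make it recurrent in a cylinder, by Atkinson's theorem. The drift is therefore uniformly negative, and this keeps forward $g$-orbits bounded modulo $\gamma$. The length-versus-volume argument of Brin, Burago and Ivanov~\cite{BBI04} shows that no unstable arc can behave in this way.

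A center line in $S_0$ that escapes to infinity would produce such a trap, with its unstable saturation as a one-way barrier. So the center lines under the gap return forever to a compact core, as they do for an Anosov flow. It follows that $S_0/\langle\gamma\rangle$ contains a closed center leaf, which is impossible in a bubble leaf. If the minimal set carries a transverse measure, its trivial holonomy produces closed center curves far from the core, again a contradiction.

Section~\ref{sec:prelim} collects the quoted results, and Section~\ref{sec:cyclic} contains three lemmas on cyclic quotients. Sections~\ref{sec:gap}--\ref{sec:center} analyze a boundary leaf. Theorem~\ref{thm:fol} is proved in Section~\ref{sec:fol}, and the remaining results in Section~\ref{sec:main}.

\section*{Disclosure of AI use}
This manuscript, including its new arguments, was produced by an AI system. It has not been refereed.

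\section{Preliminaries}\label{sec:prelim}

\subsection{Partial hyperbolicity and conventions}

Partial hyperbolicity is understood pointwise. The splitting consists of three continuous invariant line bundles, and for some $N\ge1$ all unit vectors $v^\sigma\in E^\sigma(x)$ satisfy
\[
\|Df^Nv^s\|<\min\{1,\|Df^Nv^c\|\},\qquad
\max\{1,\|Df^Nv^c\|\}<\|Df^Nv^u\|.
\]
The strong stable and unstable leaves in $M$ are injectively immersed lines. We write $W^s(y)$ and $W^u(y)$ for their lifts to the universal cover $\wt M$, and $W^s_+(y)$ for the positive stable half-leaf from $y$.

Until Section~\ref{sec:main}, the group $\pi_1(M)$ is not virtually solvable, and the three bundles have invariant orientations. Theorem~\ref{thm:fol} concerns only the foliations. In Sections~\ref{sec:cyclic}--\ref{sec:fol} we may therefore replace $f$ by an iterate that contracts stable lengths and expands unstable lengths by a factor of at least $2$. We treat the center-stable foliation; the other case follows by considering $f^{-1}$.

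\subsection{Branching foliations and their leaf spaces}

Fix invariant branching foliations $\cW^{cs}$ and $\cW^{cu}$ as in~\cite{BI08}. They have no compact leaves, since a torus tangent to $E^s\oplus E^c$ or $E^c\oplus E^u$ forces $\pi_1(M)$ to be virtually solvable~\cite{HHU11,HHU16}. Unless otherwise specified, a \emph{leaf} is a leaf of the lift of $\cW^{cs}$ to $\wt M$. A \emph{center line} is a complete $C^1$ curve tangent to $E^c$ inside a leaf. A \emph{center leaf} is a component of the intersection of a leaf with a lifted leaf of $\cW^{cu}$.

We use the following facts and their center-unstable analogues; see~\cite{BI08}, \cite[Section 3]{BFFP23} and~\cite[Section 3]{BFP23}.
\begin{enumerate}
\item[(B1)] Leaves are properly embedded $C^1$ planes, and each is a union of stable leaves. They cover $\wt M$ and may touch, but they do not cross. Deck transformations and lifts of $f$ permute them.

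\item[(B2)] The set $\cL$ of leaves is a simply connected, possibly non-Hausdorff, one-manifold, oriented by $E^u$. We write $S<T$ when a positively oriented embedded arc joins $S$ to $T$. This arc is unique and is denoted by $[S,T]$.

\item[(B3)] If $y_k\in T_k$ and $y_k\to y$, then a subsequence of the leaves $T_k$ converges to a leaf $T$ through $y$. Convergence to $T$ in $\cL$ gives $C^1$ convergence on compact subsets of $T$.

\item[(B4)] An unstable leaf meets a leaf at most once. The leaves meeting a compact unstable arc, or passing through a point, form a compact interval of $\cL$. On this interval the intersection point is a continuous nondecreasing function of the leaf.

\item[(B5)] There is a foliation $\cF^{cs}$ with smooth leaves whose leaf space in $\wt M$ is equivariantly identified with $\cL$. Corresponding leaves are uniformly $C^1$-close. Each center leaf is followed at uniformly small distance by a leaf of $\wt\cG$ in the corresponding leaves of $\wt\cF^{cs}$ and $\wt\cF^{cu}$.

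\item[(B6)] The unstable saturation of a center curve is a $C^1$ surface tangent to $E^c\oplus E^u$; see~\cite[Section 3]{BI08}.
\end{enumerate}

By (B4), an unstable leaf crosses a small foliation box at most once. Its length inside a compact set $Q\subset\wt M$ is thus bounded in terms of $Q$ alone. The same holds for stable leaves. Since leaves are planes, a curve in a leaf that is transverse to $E^s$ meets each stable leaf at most once. In particular, a center line is properly embedded in its leaf and bounds two closed \emph{sides}.

The stabilizer $\Stab(S)\subset\pi_1(M)$ of a leaf is the fundamental group of a noncompact surface, so it is free. We count the trivial group as cyclic.

\subsection{Minimal sets and transverse measures}

We identify minimal sets of $\cF^{cs}$ with minimal nonempty closed $\pi_1(M)$-invariant subsets of $\cL$. Invariant transverse measures are identified with locally finite $\pi_1(M)$-invariant measures on $\cL$. As there are no compact leaves, the following results apply.
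\begin{enumerate}
\item[(M1)] There are finitely many minimal sets~\cite[Chapter V, \S4]{HH87}. Hence each is preserved by an iterate of $f$.

\item[(M2)] An invariant transverse measure has no atoms, and its support is a finite union of minimal sets~\cite[Chapter I, \S3]{MS88}.

\item[(M3)] If a foliation has no invariant transverse measure, it admits a continuous leafwise metric of curvature $-1$. If all leaves of a compact surface lamination are conformally hyperbolic, every nonzero invariant transverse measure has negative Euler characteristic. Both statements are due to Candel~\cite{Can93}.
\end{enumerate}

\subsection{Transverse foliations and collapsed Anosov flows}\label{sec:quoted}

The map $f$ is a \emph{collapsed Anosov flow} if $f\circ h=h\circ\beta$, where $\beta$ is a self orbit equivalence of a topological Anosov flow and $h$ is continuous, homotopic to the identity, and differentiable along the orbits with nonzero derivative in $E^c$. The \emph{strong} version adds conditions on the images of the weak foliations; see~\cite[Definitions 2.7 and 2.10]{BFP23}.

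\begin{theorem}[Fenley--Potrie {\cite[Theorem B and Section 2]{FP25}}]\label{thm:FP}
Suppose that the lifted leaves of $\cF^{cs}$ and $\cF^{cu}$ are Gromov hyperbolic. Then one of the following holds.
\begin{enumerate}
\item[(a)] The foliation $\cG$ has a generalized Reeb surface.
\item[(b)] Each of $\cF^{cs}$ and $\cF^{cu}$ has a nonempty closed sublamination consisting of bubble leaves.
\item[(c)] The leaves of $\wt\cG$ are uniform quasigeodesics in the leaves of $\wt\cF^{cs}$ and $\wt\cF^{cu}$.
\end{enumerate}
Alternative \textup{(a)} is incompatible with partial hyperbolicity. If both foliations are minimal, then \textup{(b)} occurs only when they are weak stable foliations of a suspension Anosov flow.
\end{theorem}

We will not need the definition of a generalized Reeb surface. The last assertion is the final clause of~\cite[Theorem B]{FP25}. The wording there is ``the last option,'' but the bubble alternative is meant, since (c) holds for the minimal weak foliations of a geodesic flow.

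\begin{theorem}[Barthelm\'e--Fenley--Potrie {\cite[Theorems B and D]{BFP23}}]\label{thm:BFP}
Suppose that $f$ preserves transversely orientable branching foliations $\cW^{cs}$ and $\cW^{cu}$ with Gromov hyperbolic lifted leaves, in which the center leaves are uniform quasigeodesics. Then $f$ is a strong collapsed Anosov flow.
\end{theorem}

\begin{theorem}[Feng--Ures {\cite[Theorem 1.1]{FU26}}]\label{thm:FU}
A $C^1$ collapsed Anosov flow is accessible whenever the fundamental group of the ambient closed three-manifold is not virtually solvable.
\end{theorem}

\section{Strong leaves in cyclic quotients}\label{sec:cyclic}

In this section $\gamma$ is a deck transformation, possibly the identity. We say that $W^s_+(y)$ is \emph{recurrent modulo $\gamma$} if $\gamma^{i_k}y_k\to y$ for some integers $i_k$ and some points $y_k$ going to infinity along $W^s_+(y)$.

\begin{lemma}\label{lem:recurrence}
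No stable half-leaf is recurrent modulo $\gamma$.
\end{lemma}

\begin{proof}
Suppose that $W^s_+(y)$ is recurrent. Stable leaves are properly embedded in $\wt M$, so $\gamma\ne\id$ and $|i_k|\to\infty$. The half-leaf is also recurrent modulo $\gamma^m$ for each $m\ge1$. Indeed, the residues modulo $m$ that are realized by such sequences $i_k$ form a nonempty set. This set is closed under addition by continuity of the stable foliation, so it contains $0$.

Let $I=[T_-,T_+]$ be the interval of leaves through $y$. By (B1), it is also the interval of leaves through $y_k$. By (B3), every neighborhood of $I$ contains $\gamma^{i_k}I$ for large $k$. Replacing $\gamma$ by one of these powers, we may assume that $I$ and $\gamma I$ lie in a common open interval of $\cL$.

We claim that $\gamma$ fixes a leaf of $I$. Otherwise it moves all of them in the same direction, say upward. The increasing sequence $\gamma^jT_-$ cannot stay in $I$, since its limit would be fixed. Thus $\gamma^NT_->T_+$ for some $N>0$. For $|j|\ge N$, the interval $\gamma^jI$ then misses the neighborhood $(\gamma^{-N}T_+,\gamma^NT_-)$ of $I$. This contradicts recurrence.

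Let $S\in I$ be fixed by $\gamma$. Since $S$ is properly embedded, the half-leaf is recurrent in the cylinder $S/\langle\gamma\rangle$. By the Poincar\'e--Bendixson theorem it is closed there. This is impossible, because stable leaves in $M$ are lines.
\end{proof}

The next lemma is a form of the length-versus-volume argument of~\cite{BBI04}.

\begin{lemma}\label{lem:growth}
Let $g$ be a lift of a positive iterate of $f$ that commutes with $\gamma$, and let $J$ be a nondegenerate compact unstable arc. Then $\bigcup_{n\ge0}g^nJ$ is not relatively compact modulo $\gamma$.
\end{lemma}

\begin{proof}
Suppose that this union lies in $\bigcup_i\gamma^iQ$, with $Q$ compact and $J\subset Q$. Choose $b$ such that $gQ\cap\gamma^iQ=\varnothing$ unless $\gamma^i\in\{\gamma^{-b},\dots,\gamma^b\}$. Since $g$ commutes with $\gamma$, induction gives
\[
g^nJ\subset\bigcup_{|i|\le bn}\gamma^iQ.
\]
The length of an unstable leaf inside a translate of $Q$ is uniformly bounded. Hence $g^nJ$ has length $O(n)$, whereas its length is at least $2^n$ times that of $J$.
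\end{proof}

Suppose that $\Stab(S)=\langle\gamma\rangle$ is infinite cyclic. A \emph{periodic transversal} in $S$ is a $C^1$ line transverse to $E^s$ and invariant under some $\gamma^m$, $m\ne0$. The following is the usual graph transform argument; compare~\cite[Section 6]{HHU20}.

\begin{lemma}\label{lem:transversals}
Any two periodic transversals $\alpha,\alpha'$ in $S$ meet the same stable leaves. Let $D(\alpha,\alpha')<\infty$ be the maximal length of the stable arcs joining them.

Suppose that $\alpha_n$ are periodic transversals invariant under the same $\gamma^m$, that $\sum_nD(\alpha_n,\alpha_{n+1})<\infty$, and that their tangent lines converge uniformly to $E^c$. Then they converge uniformly, along stable leaves, to a $\gamma^m$-invariant center line.
\end{lemma}

\begin{proof}
Pass to a cylinder $S/\langle\gamma^m\rangle$ in which $\alpha$ and $\alpha'$ become essential simple closed curves. There are no closed stable leaves, so by Poincar\'e--Bendixson no stable half-leaf is relatively compact. A stable leaf meeting $\alpha$ crosses it exactly once, and has one half-leaf in each half-cylinder bounded by $\alpha$. If it missed $\alpha'$, one of these half-leaves would be confined to the compact region between $\alpha$ and $\alpha'$. This proves the first assertion.

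The curves $\alpha_n$ are therefore graphs over $\alpha_0$ along stable leaves, and they form a uniformly Cauchy sequence. In a small chart of $S$ they are approximate solutions of the differential equation defined by $E^c$, with errors tending uniformly to zero. Their limit is a solution.
\end{proof}

\section{Boundary leaves and their gaps}\label{sec:gap}

In Sections~\ref{sec:gap}--\ref{sec:center}, we fix a minimal set $\Lambda\ne\cL$. Since $\cL$ is connected, some leaf of $\Lambda$ is isolated in $\Lambda$ from one side. Reversing the orientation of $E^u$ if necessary, we may assume that this side is the upper one. A leaf of $\Lambda$ isolated from above will be called a \emph{boundary leaf}.

Let $S_0$ be a boundary leaf. For $x\in S_0$ and $r\in\R$, let $x_r$ be the point of $W^u(x)$ at signed distance $r$ from $x$. For a leaf $S\ge S_0$, define $w_S(x)\in[0,\infty]$ by
\[
x_{w_S(x)}\in S,
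\]
with $w_S(x)=\infty$ if $S$ misses $W^u(x)$. The set $\{w_S<\infty\}$ is open, and $w_S$ is continuous on it. By (B4),
\begin{equation}\label{eq:monotone}
S_0\le T\le S\quad\Longrightarrow\quad w_T\le w_S.
\end{equation}

If some leaf of $\Lambda$ above $S_0$ meets $W^u(x)$, there is a first one. We call it the \emph{next leaf} over $x$, denote it by $S_x$, and put $\delta(x)=w_{S_x}(x)$. If there is none, put $\delta(x)=\infty$. Because leaves can touch, the width $\delta$ may vanish. Finally, let
\[
\cV=\{S>S_0:(S_0,S)\cap\Lambda=\varnothing\}.
\]
If $S\in\cV$ and $w_S(x)<\infty$, then $w_S(x)\le\delta(x)$, and $S\le S_x$ whenever $S_x$ is defined.

Part (ii) below is a version of Dippolito's description of complementary regions~\cite{Dip78}.

\begin{lemma}\label{lem:gap}
The following properties hold.
\begin{enumerate}
\item[(i)] The set $\{\delta<\infty\}$ is open. On it, $S_x$ is locally constant and $\delta$ is continuous. The set $\{\delta=0\}$ is a union of stable leaves and is not all of $S_0$.
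\item[(ii)] For every $\eps>0$, the set $\{\delta\ge\eps\}$ is compact modulo $\Stab(S_0)$.
\item[(iii)] Some lift $g$ of a positive iterate of $f$ preserves $\Lambda$ and $S_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The leaf $S_x$ belongs to $\cV$ and meets the unstable leaves of all points near $x$. It is therefore the next leaf over these points. If $\delta(x)=0$, then $S_x$ contains $W^s(x)$, so $\delta$ vanishes on $W^s(x)$. If $\delta$ vanished identically, a single leaf $S_x\ne S_0$ would contain $S_0$. This is impossible for properly embedded planes, and (i) follows.

Now consider any boundary leaves $S_n$ and points $x^n\in S_n$ at which the width of $S_n$ is at least $\eps$. After applying deck transformations and passing to a subsequence, assume that $x^n$ converges. For large $n$ and $m$, the leaf $S_m$ meets $W^u(x^n)$ within distance $\eps/2$ of $x^n$. Thus $S_n$ and $S_m$ are comparable, and the bound on the width excludes $S_n<S_m$. By symmetry, $S_n=S_m$.

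Taking all $S_n$ equal to $S_0$, and using that $\{\delta\ge\eps\}$ is closed, gives (ii). For (iii), use (M1) to choose a lift $F$ of a positive iterate that preserves $\Lambda$. Choose $x$ with $\delta(x)>0$. The width of $F^nS_0$ at $F^nx$ is at least $\delta(x)$. Hence two of the leaves $F^nS_0$ differ by a deck transformation, which gives $g$.
\end{proof}

From now until the end of Section~\ref{sec:center}, assume that
\[
\Stab(S_0)=\langle\gamma\rangle\quad\text{is cyclic.}
\]
The map $g$ normalizes this group. Replacing $g$ by its square, we may assume that it commutes with $\gamma$. Put $G=\langle g,\gamma\rangle$.

By Lemma~\ref{lem:gap}(ii), we can choose a \emph{core} $K\subset S_0$ containing $\{\delta\ge1\}$ in its interior. It is a closed disk if $\gamma=\id$, and otherwise the strip covering an essential compact annulus of $S_0/\langle\gamma\rangle$. The closure of $S_0\setminus K$ has one or two components, which we call \emph{cusps}. Each cusp $Z$ is connected and $\gamma$-invariant. It therefore has a single next leaf $S_Z$, and $\gamma S_Z=S_Z$. From~\eqref{eq:monotone} we obtain, for $S\in\cV$,
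\begin{equation}\label{eq:cusp}
w_S(x)<\infty\text{ for some }x\in Z
\quad\Longrightarrow\quad
S\le S_Z\ \text{ and }\ w_S<1\text{ on }Z.
\end{equation}

\section{Stable trapping regions}\label{sec:trap}

By (B4), the map $(x,r)\mapsto x_r$ is a homeomorphism from $S_0\times\R$ onto an open subset of $\wt M$. Set
\[
\Omega=\{x_r:x\in S_0,\ r>0\},\qquad
\Delta=\{x_r\in\Omega:r\le\delta(x)\}.
\]
Both sets are $G$-invariant, and $\Delta$ is closed in $\Omega$ by Lemma~\ref{lem:gap}(i). The map $\gamma$ preserves the coordinate $r$, while $g$ multiplies it by a factor between $2$ and some constant $b_0$. Hence $G$ acts freely and properly discontinuously on $\Omega$. Every $G$-orbit in $\Delta$ meets $\Delta\cap\{1\le r\le b_0\}$, which is compact modulo $\gamma$ by Lemma~\ref{lem:gap}(ii). Thus $\Delta/G$ is compact.

\begin{proposition}\label{prop:trap}
Let $\cR\subset\Delta$ be $G$-invariant and closed in $\Omega$. Suppose that, for one of the two orientations of $E^s$, we have $W^s_+(y)\subset\cR$ for every $y\in\cR$. Then $\cR$ contains no nondegenerate unstable arc.
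\end{proposition}

\begin{proof}
A partition of unity on $\Omega/G$ gives a continuous function $\tau:\Omega\to\R$ with
\[
\tau\circ g=\tau+1,\qquad\tau\circ\gamma=\tau.
\]
The set $\cR\cap\{0\le\tau\le1\}$ is compact modulo $\gamma$. Choose a continuous nonvanishing $G$-invariant vector field $Y$ on $\Omega$, positively tangent to $E^s$. Since $g$ contracts $E^s$, there is $C>0$ such that, in the metric of $\wt M$,
\begin{equation}\label{eq:speed}
\|Y(y)\|\le C\,2^{-\tau(y)}
\qquad(y\in\cR,\ \tau(y)\ge0).
\end{equation}

Let $\psi_t$ be the local flow of $Y$ along stable leaves. The hypothesis and the compactness of $X=\cR/G$ show that $\psi_t$ is defined on $\cR$ for all $t\ge0$. The forward orbit of $y$ is the whole half-leaf $W^s_+(y)$, and so has infinite length. The map $\psi_1$ and the function $\varphi=\tau\circ\psi_1-\tau$ descend to $X$.

We claim that $\int\varphi\,d\mu<0$ for every ergodic $\psi_1$-invariant probability measure $\mu$ on $X$. If the integral is positive, then $\tau$ grows linearly along some forward orbit. By~\eqref{eq:speed}, this orbit has finite length, a contradiction.

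If the integral is zero, Atkinson's recurrence theorem~\cite{Atk76} applies. It gives, for almost every point of $X$, times $n_k\to\infty$ at which the orbit returns to the point and the Birkhoff sums of $\varphi$ tend to zero. Lifting, we find $y\in\cR$ and $\eta_k\in G$ such that
\[
\eta_k\psi_{n_k}(y)\longrightarrow y,
\qquad
\tau(\psi_{n_k}(y))\longrightarrow\tau(y).
\]
These two limits force $\eta_k\in\langle\gamma\rangle$ for large $k$. Then $W^s_+(y)$ is recurrent modulo $\gamma$, contrary to Lemma~\ref{lem:recurrence}. This proves the claim.

By ergodic decomposition, $\varphi$ has negative integral for every invariant probability measure. Since $X$ is compact, some Birkhoff sum of $\varphi$ is negative everywhere. Otherwise a limit of empirical measures would have nonnegative integral. Hence there are $a,b>0$ such that
\begin{equation}\label{eq:drift}
\tau(\psi_t(y))\le\tau(y)-at+b
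\qquad(y\in\cR,\ t\ge0).
\end{equation}

Let $y\in\cR$ satisfy $\tau(y)\ge0$, and let $t_0$ be the first time at which $\tau(\psi_{t_0}(y))=0$. Applying~\eqref{eq:drift} at $\psi_t(y)$ gives
\[
\tau(\psi_t(y))\ge a(t_0-t)-b\qquad(0\le t\le t_0).
\]
By~\eqref{eq:speed}, the stable arc from $y$ to $\psi_{t_0}(y)$ has length at most
\[
C\,2^b\int_0^\infty2^{-at}\,dt.
\]
Thus $\cR\cap\{\tau\ge0\}$ lies within bounded distance of $\cR\cap\{\tau=0\}$. It is therefore relatively compact in $\wt M$ modulo $\gamma$.

If $J\subset\cR$ is a compact unstable arc, then $g^nJ\subset\cR\cap\{\tau\ge0\}$ for all large $n$. By Lemma~\ref{lem:growth}, the arc $J$ is a point.
\end{proof}

\section{Center lines in a boundary leaf}\label{sec:center}

\subsection{Center lines as barriers}

\begin{proposition}\label{prop:barrier}
Let $H$ be a closed side of a center line $\rho\subset S_0$, and let $S\in\cV$. If $w_S$ is bounded on $H$, then $H\subset S$.
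\end{proposition}

\begin{proof}
Orient $E^s$ so that it points into $H$ along $\rho$. Call a $C^1$ path in a leaf \emph{positive} if its velocity has positive stable component in the splitting $E^s\oplus E^c$. For $T\in[S_0,S]$, put
\[
H_T=\{x_{w_T(x)}:x\in H\}\subset T.
\]
This set is closed, because $H$ is closed in $\wt M$ and $w_T\le w_S$ is bounded on $H$. Unstable holonomy maps a neighborhood of $H$ homeomorphically onto an open subset of $T$. Hence the frontier of $H_T$ in $T$ is the image of $\rho$.

By (B6), this frontier is a center line. The unstable saturation of $\rho$ is a connected surface transverse to $E^s$, with the saturation of $H$ on one side of it. So $E^s$ points into $H_T$ along its frontier. Since $G$ preserves the oriented splitting, we conclude that, for every $\eta\in G$,
\begin{equation}\label{eq:oneway}
\text{a positive path in $\eta T$ that starts in $\eta H_T$ stays in $\eta H_T$.}
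\end{equation}

Let $\cR$ be the closure in $\Omega$ of
\[
\Omega\cap\bigcup_{\eta\in G}\ \bigcup_{T\in[S_0,S]}\eta H_T.
\]
It is $G$-invariant and contained in $\Delta$. If $H\not\subset S$, then $w_S(x)>0$ for some $x\in H$, and by (B4) the set $\cR$ contains the arc $\{x_r:0<r\le w_S(x)\}$. By Proposition~\ref{prop:trap}, it now suffices to show that $\cR$ contains the positive stable half-leaves of its points.

Let $y\in\cR$, and let $z\ne y$ belong to $W^s_+(y)$. Choose $y_k\in\eta_kH_{T_k}$ converging to $y$. By (B3), we may assume that the leaves $\eta_kT_k$ converge to a leaf through $y$. This limit leaf contains the stable arc from $y$ to $z$. For large $k$, the leaf $\eta_kT_k$ therefore meets $W^u(z)$ at a point $z_k$, with $z_k\to z$ along $W^u(z)$. It also contains a path from $y_k$ to $z_k$ that is $C^1$-close to the stable arc, and hence positive. By~\eqref{eq:oneway}, we have $z_k\in\eta_kH_{T_k}$.

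In particular, the unstable leaf $W^u(z)=W^u(z_k)$ meets $S_0$, at some point $x$. We have $z_k=x_{r_k}$ with $r_k\ge0$, so $z=x_r$ with $r\ge0$. The value $r=0$ is impossible, since $S_0$ is a union of stable leaves and $y\notin S_0$. Thus $z\in\Omega$, and $z=\lim z_k$ belongs to $\cR$.
\end{proof}

\subsection{Returns to the core}

\begin{proposition}\label{prop:return}
If a center line $\rho\subset S_0$ contains a point $x$ with $\delta(x)>0$, then $\rho\cap K$ is not compact.
\end{proposition}

\begin{proof}
Suppose that $\rho\cap K$ is compact, possibly empty. When $K$ is a strip, each of its two ends then lies in one side of $\rho$. There are consequently two cases.
\begin{enumerate}
\item[(A)] Some side $H$ of $\rho$ has compact intersection with $K$. This includes the case $\gamma=\id$.
\item[(B)] One side $H^+$ contains the end of $K$ toward which $\gamma$ translates, and the other side $H^-$ contains the opposite end.
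\end{enumerate}

Choose $0<r<\delta(x)$ and a leaf $S_2$ through $x_r$. Then $S_2\in\cV$, and $x\notin S_2$ by (B4). So $S_2$ contains neither side of $\rho$.

Containing a given set is a closed condition on leaves. In case (A), let $S_1$ be the largest leaf of $[S_0,S_2]$ containing $H$. In case (B), let $S_1$ be the largest one containing at least one of $H^+,H^-$. Replacing $\gamma$ by its inverse if necessary, we may then assume that $S_1$ contains $H:=H^+$. In both cases, $S_1<S_2$.

Choose a compact set $K_0\subset H$ that meets every cusp met by $H$. In case (A), require that $H\cap K\subset K_0$. In case (B), the side $H$ meets both cusps, and we require that
\[
H^+\cap K\subset\bigcup_{i\ge0}\gamma^iK_0,
\qquad
H^-\cap K\subset\bigcup_{i\ge0}\gamma^{-i}K_0.
\]
This holds when $K_0$ contains a sufficiently long initial part of $H^+\cap K$.

Take $S\in(S_1,S_2]$ close to $S_1$. Since $K_0\subset S_1$, property (B3) makes $w_S$ finite, and hence bounded, on $K_0$. By~\eqref{eq:cusp}, it is bounded on every cusp met by $H$. In case (A), it is thus bounded on $H$.

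In case (B), the leaves $S$ and $\gamma S$ are comparable, because both lie in $[S_0,S_Z]$ for a cusp $Z$. If $\gamma^{-1}S\le S$, then~\eqref{eq:monotone} gives
\[
w_S(\gamma^ip)=w_{\gamma^{-i}S}(p)\le w_S(p)
\qquad(p\in K_0,\ i\ge0),
\]
so $w_S$ is bounded on $H^+$. Otherwise $\gamma S\le S$, and the same computation bounds $w_S$ on $H^-$.

In every case, Proposition~\ref{prop:barrier} shows that $S$ contains the side on which $w_S$ is bounded. This contradicts the maximality of $S_1$.
\end{proof}

\subsection{A periodic center leaf}

\begin{proposition}\label{prop:closed}
We have $\gamma\ne\id$, and $S_0$ contains a center leaf invariant under a nontrivial power of $\gamma$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:gap}(i), there is a center leaf $\rho\subset S_0$ through a point where $\delta>0$. It is closed in $S_0$, and $\rho\cap K$ is noncompact by Proposition~\ref{prop:return}. Hence $\gamma\ne\id$, and there are distinct integers $i_k$ and points $y_k\in\rho$ such that $\gamma^{-i_k}y_k$ converges to some $z\in K$. Put $s=W^s(z)$. Discarding finitely many terms, we may assume that $\rho$ crosses $\gamma^{i_k}s$ near $\gamma^{i_k}z$ for every $k$.

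Take the arc of $\rho$ between two of these crossings, and let $m\ne0$ be the difference of their exponents. Slide one end of the arc along stable leaves until its endpoints differ by $\gamma^m$. Its translates under $\langle\gamma^m\rangle$ then form, after smoothing, a periodic transversal $\alpha$. By Lemma~\ref{lem:transversals}, this transversal meets all the leaves $\gamma^is$.

The curves $g^n\alpha$ are invariant under $\gamma^m$ and satisfy
\[
D(g^n\alpha,g^{n+1}\alpha)\le2^{-n}D(\alpha,g\alpha).
\]
By domination, their tangent lines converge uniformly to $E^c$. Lemma~\ref{lem:transversals} gives a $\gamma^m$-invariant center line $c=\lim g^n\alpha$. It remains to show that $c$ is a center leaf.

The curve $\rho$ crosses every stable leaf separating $\gamma^{i_k}s$ from $\gamma^{i_l}s$. Thus, for each $N$, some compact arc $\rho_N\subset\rho$ is the stable holonomy image of an arc of $\alpha$ comprising $N$ periods. As $n\to\infty$, the stable distance from $g^n\rho_N$ to the corresponding $N$ periods of $c$ tends uniformly to zero.

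Translating by powers of $\gamma^m$ and letting $N\to\infty$, we obtain arcs, each inside a center-unstable leaf, that converge to $c$ uniformly on compact sets. By the center-unstable version of (B3), a subsequence of these leaves converges to a leaf $U$ containing $c$. Hence $c$ is a component of $S_0\cap U$.
\end{proof}

\section{Transverse measures and bubble leaves}\label{sec:fol}

\subsection{Measured minimal sets}

\begin{lemma}\label{lem:stabilizers}
Suppose that a minimal set $\Lambda$ is the support of an invariant transverse measure $\nu$. Then all leaves of $\Lambda$ have cyclic stabilizers. If $\gamma\ne\id$ generates the stabilizer of $S\in\Lambda$, it generates the stabilizers of all nearby leaves of $\Lambda$.
\end{lemma}

\begin{proof}
Suppose that a deck transformation $\eta$ fixes $S\in\Lambda$, and let $T\in\Lambda$ be close to $S$. The interval between $T$ and $\eta T$ has measure zero, because $\eta$ preserves $\nu$ and the orientation. If $\eta T\ne T$, then the open interval between $T$ and $\eta^2T$ is a null neighborhood of $\eta T\in\Lambda$. This is impossible. So $\eta$ fixes all leaves of $\Lambda$ near $S$.

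If one stabilizer were nonabelian, two noncommuting elements would fix a nonempty open subset of $\Lambda$. By minimality, every leaf of the corresponding lamination in $M$ would have nonabelian fundamental group, and so would be conformally hyperbolic. By (M3), the measure $\nu$ would have negative Euler characteristic. But the tangent bundle of $\cF^{cs}$ is isomorphic to the trivial bundle $E^s\oplus E^c$, so this Euler characteristic is zero. The stabilizers are therefore abelian and free, hence cyclic.

Finally, represent $\gamma$ by a simple loop in the cylindrical leaf of $\cF^{cs}$ corresponding to $S$. It lifts to essential simple loops in the nearby leaves of the lamination. These leaves are cylinders, so the lifted loops generate their fundamental groups.
\end{proof}

\begin{proposition}\label{prop:full}
A minimal set supporting an invariant transverse measure is all of $\cL$.
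\end{proposition}

\begin{proof}
Suppose that $\Lambda\ne\cL$ is such a set, and let $S_0$ be a boundary leaf. By Lemma~\ref{lem:stabilizers}, Sections~\ref{sec:gap}--\ref{sec:center} apply; we keep their notation. Proposition~\ref{prop:closed} gives $\gamma\ne\id$ and a periodic transversal in $S_0$, invariant under some $\gamma^m$.

All leaves of $\Lambda$ near $S_0$ have stabilizer $\langle\gamma\rangle$. Push the transversal to these leaves along the lift of a smooth vector field transverse to $E^s\oplus E^c$. We obtain a $C^1$-continuous family of $\gamma^m$-invariant transversals, indexed by a compact neighborhood of $S_0$ in $\Lambda$. Let $\cA$ be the family of all their deck translates, each regarded as lying in a specified leaf.

A member of $\cA$ in a leaf $T$ is invariant under the $m$th power of a generator $\gamma_T$ of $\Stab(T)$. These curves have uniformly bounded length in the cylinders $T/\langle\gamma_T^m\rangle$, and their angles with $E^s$ are bounded away from zero. By minimality and compactness, there is $R$ such that every point of every $T\in\Lambda$ lies within leafwise distance $R$ of a member of $\cA$ in $T$.

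Each point of $T/\langle\gamma_T^m\rangle$ thus lies in a compact annulus bounded by two of these curves. Its stable half-leaves must leave the annulus. By Lemma~\ref{lem:transversals}, every stable leaf in $T$ therefore meets every periodic transversal in $T$.

This crossing is uniform. For fixed $R'$, consider the triples $(T,\alpha,z)$ in which $\alpha\in\cA$ lies in $T$ and $z\in T$ is within leafwise distance $R'$ of $\alpha$. They form a compact set modulo deck transformations. For each triple a stable arc joins $z$ to $\alpha$, and it persists for nearby triples by transversality. The lengths of these arcs are hence bounded by a constant $\ell(R')$.

Fix $x\in S_0$. For $n\ge0$, choose $\alpha_n\in\cA$ in $S_0$ within distance $R$ of $g^{-n}x$. Modulo $\gamma^m$, both $\alpha_n$ and $g\alpha_{n+1}$ have bounded length and pass within bounded distance of $g^{-n}x$. So there is $\ell$, independent of $x$ and $n$, such that $D(\alpha_n,g\alpha_{n+1})\le\ell$. It follows that
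\[
D(g^n\alpha_n,g^{n+1}\alpha_{n+1})\le2^{-n}\ell.
\]
By domination, the tangent lines of $g^n\alpha_n$ converge uniformly to $E^c$. Lemma~\ref{lem:transversals} yields a $\gamma^m$-invariant center line $\rho$ with $D(\alpha_0,\rho)\le2\ell$.

Modulo $\gamma^m$, the curve $\rho$ lies in a ball about $x$ whose radius does not depend on $x$. Choosing $x$ far enough from $K$, we get $\rho\cap K=\varnothing$. On the other hand, $\rho$ meets every stable leaf of $S_0$, so it contains a point where $\delta>0$ by Lemma~\ref{lem:gap}(i). This contradicts Proposition~\ref{prop:return}.
\end{proof}

\subsection{Proof of the foliation theorem}

\begin{proof}[Proof of Theorem~\ref{thm:fol}]
Suppose that $\cF^{cs}$ has a nonzero invariant transverse measure $\nu$. By (M2), we may assume that its support is a minimal set. By Proposition~\ref{prop:full}, this support is $\cL$.

Take a smooth flow transverse to $\cF^{cs}$, and reparametrize its orbits by $\nu$. This is possible because $\nu$ has full support and no atoms. The new flow is complete by compactness of $M$, and it sends leaves to leaves by holonomy invariance. Its lift induces a transitive flow on $\cL$ that commutes with $\pi_1(M)$. Thus $\cL$ is a line on which $\pi_1(M)$ acts by translations. The kernel of this action is the stabilizer of a leaf, which is cyclic by Lemma~\ref{lem:stabilizers}. So $\pi_1(M)$ is solvable, a contradiction.

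By (M3), the lifted leaves of $\cF^{cs}$ are then hyperbolic planes for a leafwise metric uniformly comparable to the given one. This proves (i).

For (ii), choose a minimal set $\Lambda$ consisting of bubble leaves. Suppose that $\Lambda\ne\cL$. Let $S_0$ be a boundary leaf, and let $L_0$ be the corresponding leaf of $\wt\cF^{cs}$. The group $\Stab(S_0)$ acts on the hyperbolic plane $L_0$ as a torsion-free Fuchsian group. It fixes the common ideal point of the rays of $\wt\cG$, so it is cyclic.

By Proposition~\ref{prop:closed}, a center leaf of $S_0$ is invariant under a nontrivial element of this group. That element is not parabolic, since essential loops in leaves of $\cF^{cs}$ have length bounded away from zero. The leaf of $\wt\cG$ in $L_0$ given by (B5) therefore follows its axis in both directions. The two rays of this leaf converge to distinct ideal points, contrary to the bubble property. Hence $\Lambda=\cL$, and $\cF^{cs}$ is minimal.
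\end{proof}

\section{Classification and accessibility}\label{sec:main}

We now drop the standing orientation hypothesis and return to the original map $f$.

\begin{proof}[Proof of Theorem~\ref{thm:class}]
Assume first that the three bundles have invariant orientations. By Theorem~\ref{thm:fol}(i), the lifted leaves of $\cF^{cs}$ and $\cF^{cu}$ are Gromov hyperbolic. So Theorem~\ref{thm:FP} applies, and its alternative (a) is excluded by partial hyperbolicity.

If alternative (b) held, both foliations would be minimal by Theorem~\ref{thm:fol}(ii). The last assertion of Theorem~\ref{thm:FP} would then give a suspension Anosov flow on $M$, making $\pi_1(M)$ virtually solvable. Hence alternative (c) holds. By (B5), the center leaves are uniform quasigeodesics in the leaves of the branching foliations, which are transversely oriented by $E^u$ and $E^s$. Theorem~\ref{thm:BFP} shows that $f$ is a strong collapsed Anosov flow.

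In general, pass to the finite cover defined by the common kernel of the orientation characters of the three bundles. Its fundamental group is not virtually solvable. The map $f$ lifts to this cover, and the square of the lift preserves the three orientations. The first case applies to this square.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:class}, a lift $\hat f$ of a positive iterate of $f$ to a connected finite cover is a collapsed Anosov flow. It is accessible by Theorem~\ref{thm:FU}. The strong leaves of $\hat f$ project to those of $f$, so $f$ is accessible.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:all}]
By Theorem~\ref{thm:main}, the fundamental group is virtually solvable. Lift $f$ to a characteristic finite cover with solvable fundamental group. The lift is not accessible, since $f$ is not. By~\cite[Corollary 1.5]{HS21}, it either has a torus tangent to $E^s\oplus E^u$, or it is an Anosov diffeomorphism with a foliation tangent to $E^s\oplus E^u$.

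In the first case, the torus is an accessibility class of the lift. Its deck translates are equal to it or disjoint from it, so it projects to a closed surface tangent to $E^s\oplus E^u$. In the second case, the leaves are the accessibility classes, and both the foliation and the Anosov property descend.
\end{proof}

\end{document}
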